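# Long-range order of easy-plane ferromagnets with single-ion anisotropy in a perpendicular external field

Claude

*Autonomous unpublished manuscript*

PACS numbers: 75.10.Jm, 75.30.Gw, 05.30.Jp

## Abstract

We study the spin-$S$ Heisenberg ferromagnet, $S\ge1$, with an easy-plane single-ion anisotropy $D$ in a field $h$ along the hard axis. Spin-wave methods predict a phase transition at $h_c=(2S-1)D$, but they assume the order whose onset they describe. Here the order is proved. On the simple cubic lattice, for every sufficiently small fixed $D/J$ and every field $|h|<h_c$, all ground states have long-range order in the easy plane in the thermodynamic limit. The order parameter lies between two constant multiples of $(h_c^2-h^2)^{1/2}$, so the transition is continuous and its critical exponent is exactly $1/2$. The proof rests on a variational inequality for one inserted spin deviation and does not use reflection positivity.

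## 1 Introduction

An easy-plane ferromagnet in a perpendicular field is one of the simplest magnets expected to have a quantum phase transition. A strong field saturates the spins. In a weaker field they should tilt towards a common direction in the easy plane, and so break the rotation symmetry about the field.

Several approximate methods have been developed for this system. The matching of matrix elements [1] treats the anisotropy perturbatively. Zhou and Tao [2] combined the Holstein-Primakoff method with their characteristic angle (CA) transformation, and obtained for $S=1$ a real magnon spectrum, the magnetization curve and a transition at $h_c=D$. Related spin-one models were later studied by generalized spin waves and quantum Monte Carlo [3], and such transitions are now described as Bose-Einstein condensation of magnons [4]. The analytical methods expand around an ordered state, so they cannot show that the true ground state is ordered.

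The standard rigorous tool is reflection positivity [5,6]. It fails for the ferromagnetic Heisenberg exchange [7] and is also lost in a perpendicular field. Recent preprints go beyond it in other models. They treat the isotropic ferromagnet at low temperature [8], the dilute hard-sphere Bose gas [9] and the half-filled Hubbard model [10]. None covers the present system, which has no SU(2) symmetry and whose magnons are in general neither dilute nor at half filling. To our knowledge its in-plane order has not been proved at any field.

The present work proves this order for weak anisotropy throughout $|h|<h_c$. We add one spin deviation at a random position and show that it cannot be identified afterwards. Second-moment arguments of this kind, in which only encounters between two copies have a cost, were used for directed polymers [11], perturbed lattices [12] and the Bose gas [9]. The new ingredients are a form of the argument that needs only the variational principle, and a resampling bound on the local energy.

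Section 2 gives the model and the result. Section 3 reduces the result to one inequality, which is proved in Sections 4 and 5. Section 6 compares with earlier work, and Section 7 concludes.

## 2 Easy-plane case

On the periodic cubic lattice with $L^3$ sites, the Hamiltonian is
$$H=-J\sum_{(i,j)}{\bf S}_i\cdot{\bf S}_j+D\sum_i(S_i^z)^2-h\sum_iS_i^z ,\qquad J,D>0. \tag{1}$$
Each nearest-neighbor bond is counted twice, as in Ref. [2]. By symmetry we take $h\ge0$. Put $h_c=(2S-1)D$ and
$$m_z=L^{-3}\langle S^z_{\rm tot}\rangle,\qquad m_\perp^2=L^{-6}\langle (S^x_{\rm tot})^2+(S^y_{\rm tot})^2\rangle .$$

**Theorem.** *For each $S\ge1$ there are $d_0,C>0$ with the following property. If $d=D/J\le d_0$, $0\le h<h_c$ and $L\ge L_0(S,d,h/h_c)$, then every ground state of (1) satisfies*
$$|\log d|^{-C}\le\frac{m_\perp^2}{S^2(1-h^2/h_c^2)}\le1+Cd^{3/10}, \tag{2}$$
$$\left|\frac{S-m_z}{S(1-h/h_c)}-1\right|\le Cd^{3/10}. \tag{3}$$
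*For $h\ge h_c$, $m_z\to S$ and $m_\perp\to0$ as $L\to\infty$.*

The main assertion is the lower bound in (2). From now on $J=1$, $D$ is small and $L$ is large. The constant $C$ may change from line to line and depends only on $S$.

### 2.1 Transformation to a lattice gas

We use the usual exclusion-process form of the exchange [13]. Write each spin as a sum of $2S$ spins one-half, called *slots*. A down spin at slot $u$ is a particle ($\eta_u=1$) and an up spin is a hole. Two distinct slots form an *edge* $e$ if their sites are equal or nearest neighbors. Distances are taken between sites, in the maximum norm.

Let $T_{uw}$ exchange two slots. Up to a constant, (1) is the restriction to states symmetric on each site of
$$H=K+U,\qquad K=\sum_e(1-T_e),\qquad U=2D\sum_x\sum_{\{u,u'\}\subset x}(\eta_u-\rho)(\eta_{u'}-\rho), \tag{4}$$
where the last sum runs over pairs of distinct slots at $x$, and
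$$\rho=\frac{h_c-h}{2h_c},\qquad \mu=h_c\rho .$$
By the Perron-Frobenius theorem, (4) has a unique ground state for each particle number $N$, and this state is positive. It is therefore symmetric on each site. Both observables conserve $N$, so it suffices to treat one such normalized state $\psi$ whose energy $E$ is the lowest over all $N$.

If $A$ counts the pairs of particles on a common site, then $U=2DA-2\mu N+{\rm const}$. For $h\ge h_c$ this forces $N\le1$, which proves the last statement of the theorem. Hence we assume $0<\rho\le1/2$.

### 2.2 Elementary inequalities

For a real wave function $f$, not necessarily normalized, write $\langle\cdot\rangle_f=\langle f,\cdot f\rangle$ and
$$k_e(f)=\tfrac12\|f-T_ef\|^2,\qquad Q(f)=\langle H-E\rangle_f\ge0 .$$
Let $K_X(f)$ be the sum of $k_e(f)$ over the edges inside a set $X$ of sites.

We also use *tagged* functions $g(\zeta;u,w)$, where $u\ne w$ are holes of the configuration $\zeta$, and similarly functions with one tag. Exchanges move particles and tags together, while $U$ depends only on $\zeta$. With $\bar g^2=\sum_{u,w}g^2$,
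$$Q(g)=Q(\bar g)+\sum_e\,[k_e(g)-k_e(\bar g)] . \tag{5}$$
Each bracket is nonnegative, by the triangle inequality for each $\zeta$. Configurations in which $e$ is empty contribute nothing to $k_e(\bar g)$, so
$$Q(g)\ge\tfrac12\sum_e\|1_{\{e\ {\rm empty}\}}(g-T_eg)\|^2 . \tag{6}$$

If functions $c_j$ satisfy $\sum_jc_j^2=1$, and $c^e$ denotes $c$ after the exchange $e$, then
$$\sum_jQ(c_jf)=Q(f)+\sum_e\Big\langle f,\Big(1-\sum_jc_jc_j^e\Big)T_ef\Big\rangle . \tag{7}$$
Writing a distant exchange as a product of edge exchanges gives, for any cube $X$ and $t\ge1$,
$$\sum_{u,w\in X,\ |u-w|\le t}\|f-T_{uw}f\|^2\le Ct^5K_X(f). \tag{8}$$
Indeed, each path has length at most $Ct$, and each edge lies on at most $Ct^4$ paths. Equations (7) and (8) also hold when the slots carry tags or other labels.

Finally, take a cube of side $t$ and a point $y$ within distance $Ct$ of it. Join $y$ to a uniformly random point of the cube by a shortest lattice path that follows the straight segment. We call this a *random ray*. The volume of a cone gives
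$${\rm Prob}(\text{the ray visits }y')\le C(1+|y-y'|)^{-2}. \tag{9}$$

## 3 Insertion of one spin deviation

Let $Z=2SL^3-N$ be the number of holes in $\psi$. For a configuration $\eta$ of $N+1$ particles and $u,w\in\eta$, define
$$v_u(\eta)=\psi(\eta-u),\qquad \phi^2=\sum_{u\in\eta}v_u^2,\qquad F_{uw}=\frac{v_uv_w}{\phi}.$$
All three functions have squared norm $Z$. The weight $v^2$ describes a particle added at a uniformly random hole. The weight $F^2$ describes two independent guesses, given $\eta$, of which particle was added.

Let $\tau$ be the exchange on an edge, and put $I=\sum_uv_u(\eta)v_{\tau u}(\tau\eta)$. Then
$$\sum_{u,w}F_{uw}(\eta)F_{\tau u,\tau w}(\tau\eta)=\frac{I^2}{\phi(\eta)\phi(\tau\eta)}\ge2I-\phi(\eta)\phi(\tau\eta).$$
Hence $K(F)\le2K(v)-K(\phi)$, and $K(v)=ZK(\psi)$. The potential obeys the corresponding identity
$$\sum_{\eta,u,w}F_{uw}^2\,[U(\eta-u)+U(\eta-w)-U(\eta)]=2Z\langle U\rangle_\psi-\langle U\rangle_\phi .$$
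Adding the two and using $\langle H\rangle_\phi\ge EZ$, we obtain
$$K(F)+\sum_{\eta,u,w}F_{uw}^2\,[U(\eta-u)+U(\eta-w)-U(\eta)-E]\le0 . \tag{10}$$

Exchanges do not mix the terms $u\ne w$ with the terms $u=w$, so we treat them separately. Put
$$g(\zeta;u,w)=F_{uw}(\zeta+u+w),\qquad p(g)=\sum_\zeta\sum_{u\ne w\ \text{on one site}}g^2,\qquad q=\sum_{\eta,u}F_{uu}^2 .$$
For $u\ne w$, the bracket in (10) equals $U(\zeta)-E$, less $2D$ if $u$ and $w$ share a site. These terms contribute $Q(g)-2Dp$.

For $u=w$, the bracket equals $U(\eta-u)-E+2\mu-2D\sum_{u'}\eta_{u'}$, where $u'$ runs over the other slots on the site of $u$. The part $U(\eta-u)-E$ and the kinetic term together are nonnegative, by (5) with one tag. Also $F_{uu}=F_{uu'}$ when $u'$ is occupied, because $\psi$ is symmetric on each site. These terms therefore contribute at least $2\mu q-2Dp$. Thus
$$Q(g)+2\mu q\le4D\,p(g). \tag{11}$$

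The two guesses behave like tagged holes with a weak attraction on a common site. We must show that this attraction cannot bind them. Set $r=\lceil(\log D)^2\rceil$. Sections 4 and 5 prove that every nonnegative $g$, symmetric in its tags, satisfies
$$p(g)\le r^C\big[Q(g)+L^{-3}\|g\|^2\big]. \tag{12}$$

For small $D$ we have $4Dr^C\le1/2$. Then (11) and (12) give $p\le2r^CZ/L^3$ and
$$q\le2p/\rho\le4r^CZ/(\rho L^3).$$
Now $(S^-_{\rm tot}\psi)(\eta)=\sum_uv_u$. Hölder's inequality gives $\phi^2\le(\sum_uv_u)(\sum_uF_{uu}^2)^{1/2}$, and summing over $\eta$ gives $Z^2\le q\|S^-_{\rm tot}\psi\|^2$. Together with the Cauchy-Schwarz upper bound, this yields
$$\frac{\rho ZL^3}{4r^C}\le\|S^-_{\rm tot}\psi\|^2\le(N+1)Z . \tag{13}$$
Since $m_\perp^2=L^{-6}\|S^-_{\rm tot}\psi\|^2+O(L^{-3})$ and $4\rho(1-\rho)=1-h^2/h_c^2$, Eq. (2) follows from (13) and (3). It remains to prove (3) and (12).

## 4 Local energy

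### 4.1 A single cube

We begin with a cell estimate in the spirit of Ref. [14]. Let $s=\lceil(D^{-3/5}/\rho)^{1/3}\rceil$, $B_y=y+\{0,\dots,s-1\}^3$ and $\bar N=2S\rho s^3$. Then
$$D^{-3/5}\le\bar N\le CD^{-3/5},\qquad s^2\mu\bar N\le C,\qquad \mu s^{-3}\le\mu^{8/5}. \tag{14}$$
For such a cube $B$, containing $N_B$ particles, put $\Delta_B=(\sqrt{N_B}-\sqrt{\bar N})^2$. We claim that for fixed $\theta\in(0,1]$ and small $D$,
$$\theta K_B+U_B\ge\mu\Delta_B-C_\theta\,\mu . \tag{15}$$

It suffices to take a normalized $f$ with $N_B=n\ge1$, the case $n=0$ being immediate. Choose a slot $u$, another slot $u'$ on its site, and a random ray $\gamma$ from $u'$ to a slot $w\ne u$ of $B$, avoiding $u$. Then
$$\big|\,\|\eta_u\eta_wf\|-\|\eta_u\eta_{u'}f\|\,\big|\le\sum_{e\in\gamma}\|\eta_u(f-T_ef)\| .$$
Square this and apply Cauchy-Schwarz with the weights $n^{2/3}+|e-u|^2$, whose reciprocals sum to at most $Cn^{-1/3}$. Average with (9) and sum over $u$. In every configuration $\sum_u\eta_u(1+|e-u|)^{-2}\le Cn^{1/3}$, so the result is at most $Cn^{2/3}K_B(f)$. The triangle inequality now gives
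$$\Big[\frac{n(n-1)}{2Ss^3}\Big]^{1/2}\le\Big[\frac{2\langle A_B\rangle_f}{2S-1}\Big]^{1/2}+Cn^{1/3}K_B(f)^{1/2}.$$
We have $U_B=2DA_B-2\mu n+\mu\bar N$ and $D\bar N^{5/3}\le C$. With $t=n/\bar N$, another use of Cauchy-Schwarz gives
$$\langle\theta K_B+U_B\rangle_f\ge\mu\Big[\frac{\bar Nt^2-t}{1+C_\theta t^{2/3}/\bar N}-2\bar Nt+\bar N\Big].$$
For $t\le10$ the bracket is at least $\bar N(t-1)^2-C_\theta$. For $t>10$ and large $\bar N$ the fraction exceeds $3\bar Nt$. Both cases imply (15).

The product state of density $\rho$ has zero energy in (4), so $E\le0$. Average (15) over all cubes in the state $\psi$, with $\theta=1$. Convexity of $\Delta_B$ gives $(\sqrt{Ns^3/L^3}-\sqrt{\bar N})^2\le C$. Hence $N=2S\rho L^3(1+O(D^{3/10}))$, which is (3).

### 4.2 Partial resampling

For a set $X$ of sites, let $X^t$ be its $t$-neighborhood, and define
$$W(X)=s^{-3}\sum_{y\in X}\big[K_{B_y}(f)+\mu\langle\Delta_{B_y}\rangle_f\big].$$
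Note that $K_X(f)\le2W(X^s)$. Put
$$\lambda=\log(1/\mu),\qquad \ell=\lambda\mu^{-1/2},\qquad \ell'=\lambda^3\mu^{-1/2},\qquad \varepsilon=D^{1/20}.$$
We shall prove that for every $X$ and every $f\ge0$,
$$Q(f)\ge\tfrac18W(X^{\ell'})-\varepsilon|X|\,\|f\|^2 . \tag{16}$$
The error is thus small even for a region larger than the healing length $\mu^{-1/2}$, and it does not grow with $L$.

*The trial state.* Normalize $f$. Let $\alpha_y=\frac34\exp[-{\rm dist}(y,X^s)/\ell]$ if this distance is at most $\ell'$, and $\alpha_y=0$ otherwise. Define $\kappa_x\in[0,\frac12]$ by
$$1-(1-\kappa_x)^2=s^{-3}\sum_{y:\,x\in B_y}\alpha_y .$$
Draw $\eta$ from $f^2$. Independently at each slot, with probability $\kappa$, replace its value by a new one that equals 1 with probability $\rho$. Call the result $\eta'$, its law ${\sf M}_\kappa f^2$, and put $f'=({\sf M}_\kappa f^2)^{1/2}$. The potential at $x$ is multiplied on average by $(1-\kappa_x)^2$, so
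$$\langle U\rangle_{f'}=\langle U\rangle_f-s^{-3}\sum_y\alpha_y\langle U_{B_y}\rangle_f . \tag{17}$$

The squared distance $\|\sqrt P-\sqrt{P'}\|^2$ between probability laws is jointly convex and does not increase under a Markov kernel. Therefore
$$k_e(f')\le(1+\theta)k_e(f)+\theta^{-1}d_e^2,\qquad d_e=\big\|({\sf M}_\kappa f^2)^{1/2}-({\sf M}_{\kappa^e}f^2)^{1/2}\big\| . \tag{18}$$
If $\kappa$ is equal at both ends of $e$, then $k_e(f')\le k_e(f)$. Inside a cube $B_y$ with $y\in X$ we have $\kappa=\frac12$. Both ends are then resampled with probability $\frac14$, so $k_e(f')\le\frac34k_e(f)$.

*The cost $d_e$.* Consider a cube $B=B_y$ with ${\rm dist}(y,X^s)\le\ell'-3s$. On it, $\log\kappa$ changes by at most $C/\ell$ per step. Let $P_\kappa(\eta_u'|\eta_u)$ be the one-slot kernel, and put
$$z_u=\kappa\,\partial_\kappa\log P_\kappa(\eta_u'|\eta_u),\qquad \hat z_u={\mathbb E}[z_u|\eta'].$$
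Direct calculation gives $|z_u|\le1$ and
$${\mathbb E}[z_u|\eta]=0,\qquad {\mathbb E}[z_u\eta_u'|\eta]=\kappa_u(\rho-\eta_u),\qquad {\mathbb E}[z_u^2|\eta]\le\eta_u+\rho . \tag{19}$$
Since $P_{\kappa'}/P_\kappa=1+(\kappa'/\kappa-1)z$ and $(\sqrt t-1)^2\le(t-1)^2$, an edge $e=\{u,w\}$ satisfies
$$d_e^2\le C\ell^{-2}\,{\mathbb E}(\hat z_u^2+\hat z_w^2)+C\ell^{-4}\,{\mathbb E}z_u^2 . \tag{20}$$

Write $\Theta=\langle\Delta_B\rangle_f+1$. By (14), $s^2\ell^{-2}\langle N_B+\bar N\rangle_f\le C\Theta$. We show that
$$\sum_{u\in B}{\mathbb E}\hat z_u^2\le C\,[s^2K_B(f)+\Theta]. \tag{21}$$
In the formula for $z_u$, freeze $\kappa$ at one of its values on $B$, leaving the probability law unchanged. This changes $z_u$ by at most $C(s/\ell)(\eta_u+\rho)$, so it suffices to prove (21) for the frozen variables.

For $c=0,1$, let $n_c$ count the slots of $B$ with $\eta_u'=c$, and let $\Sigma_c$ be the sum of $z_u$ over them. Omitting terms with $n_c=0$, we have
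$$\sum_{u\in B}{\mathbb E}\hat z_u^2\le\sum_c{\mathbb E}\frac{\Sigma_c^2}{n_c}+\sum_c{\mathbb E}\,\frac1{2n_c}\sum_{\eta'_u=\eta'_w=c}(\hat z_u-\hat z_w)^2 . \tag{22}$$

For the first sum, condition on $\eta$. If $|N_B-\bar N|>\bar N/2$, use $\Sigma_c^2/n_c\le\sum_uz_u^2$, whose mean is at most $C(N_B+\bar N)\le C\Delta_B$. Otherwise (19) and independence give
$${\mathbb E}[\Sigma_c^2|\eta]\le C[(N_B-\bar N)^2+s^2\ell^{-2}\bar N^2+\bar N]\le C\bar N(\Delta_B+1).$$
Here $n_c$ has mean $\bar n_c\ge\bar N/4$ and variance at most $\bar n_c$. As $\Sigma_c^2/n_c\le n_c$, the event $n_c<\bar n_c/2$ contributes at most 2, by Chebyshev's inequality. The first sum is therefore at most $C\Theta$.

For the second sum, let $\Psi(\eta,\eta')$ be the square root of the joint law, with exchanges acting on both configurations. If $\eta_u'=\eta_w'$, then
$$f'(\eta')^2(\hat z_u-\hat z_w)=\sum_\eta[\Psi^2-(T_{uw}\Psi)^2]z_u ,$$
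and hence
$$f'(\eta')^2(\hat z_u-\hat z_w)^2\le4\sum_\eta(\Psi-T_{uw}\Psi)^2 .$$
Choose a third slot $o$ uniformly in $B$, and carry out $T_{uw}$ by exchanging $(u,o)$, then $(u,w)$, then $(o,w)$. In each step the slot left out carries the value $c$ of $\eta'$. Summing over that slot cancels the factor $1/n_c$. By (8), the second sum is at most $Cs^2K_B(\Psi)$. The likelihood ratio used for (20) also gives
$$K_B(\Psi)\le2K_B(f)+C\ell^{-2}\langle N_B+\bar N\rangle_f .$$
This proves (21).

Equations (20) and (21) give $\sum_{e\subset B}d_e^2\le C\lambda^{-2}[K_B(f)+\mu\Theta]$. On the remaining outer rim of the support of $\kappa$, the trivial bound is $d_e^2\le C\max_e\kappa\le Ce^{-\lambda^2}\le\mu^2$.

*Iteration.* Insert these bounds and (15), (17), (18) into $\langle H\rangle_{f'}\ge E$. We find
$$Q(f)\ge\tfrac14W(X)-C(\theta+\theta^{-1}\lambda^{-2})W(X^{2\ell'})-C_\theta\,\mu^{8/5}|X^{2\ell'}| .$$
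Fix $\theta$ small, and then take $D$ small, so that the second coefficient is at most $\frac18$. Apply the inequality to the successive $2\ell'$-neighborhoods $X_1,X_2,\dots$ of $X$, and sum with weights $2^{-j}$. The $W$ terms telescope to $\frac18W(X_1)$. The errors sum to at most $C\lambda^9\mu^{1/10}|X|\le\varepsilon|X|$. This proves (16).

## 5 Motion of the tags

By (6), a tag moves freely among the holes of a frozen configuration. To prove (12), we show that these holes form a well-connected three-dimensional network, except on configurations that cost energy. Joint bounds on bad cells from local energy penalties, followed by detours around those cells, are also used in Ref. [9].

### 5.1 Defects

Fix a center $x$ and use the coarse lattice ${\mathbb L}=x+r{\mathbb Z}^3$ within distance $L/4$ of $x$. A site is *open* if it contains a hole. A *plaquette* is the square of $(r+1)^2$ sites spanned by an elementary square of ${\mathbb L}$. A *domino* consists of two plaquettes sharing a side, either flat or folded at a right angle.

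Call $y\in{\mathbb L}$ a *defect* if some domino containing a plaquette with corner $y$ has no open lengthwise crossing. Let $\Pi_y$ be the indicator of this event.

Let $P(t)$ be the probability of a defect when the slots are occupied independently with probability $t$. A site is then closed with probability at most $t^2$. By planar duality, a domino without a crossing has a closed path across its width, with diagonal steps allowed. In a shortest such path, no two nonconsecutive sites are adjacent, even diagonally.

To count these paths, classify each step as axial, diagonal without a right-angle turn, or diagonal with such a turn. The numbers of allowed next steps of the three types are at most $(1,2,0)$, $(2,1,2)$ and $(2,1,1)$, respectively. The last row uses the fact that two successive right-angle turns in the same sense are excluded. This matrix maps $(17,25,20)$ to $(67,99,79)$, so its spectral radius is at most $3.96$. Thus $P(t)\le Cr(3.96t^2)^r$.

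For $t>1.002\rho$ we use $P(t)\le Crt\le Cr(\sqrt t-\sqrt\rho)^2$. For smaller $t$ we use $\rho\le\frac12$. Altogether,
$$P(t)\le Cr\big[(\sqrt t-\sqrt\rho)^2+0.995^r\rho\big]. \tag{23}$$

Let $R$ be a multiple of $r$ between $\mu^{-1/2}$ and $2\mu^{-1/2}$, and define
$$\Phi(y)=\sum_{y'\in{\mathbb L},\ |y'-y|\le4R}\frac{\Pi_{y'}}{(1+|y'-y|/r)^2}.$$
We claim that
$$\langle\Phi(y)\rangle_f\le r^C\big[W(\{y\}^{10R})+D\|f\|^2\big]. \tag{24}$$

To see this, choose a site $y''$ uniformly within distance $R$ of $y$, and then a slot $w$ uniformly in $B_{y''}$. Each slot is chosen with probability at most $CR^{-3}$. Put
$$\bar\eta={\mathbb E}_w\eta_w,\qquad a(u)^2={\mathbb E}_w\|f-T_{uw}f\|^2 .$$
The indicator $\Pi_{y'}$ depends on slots $u_1,\dots,u_k$ with $k\le Cr^2$. Exchange them with $k$ independent samples of $w$. With probability at least $\frac12$ all $2k$ slots are distinct, and the triangle inequality gives
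$$\langle\Pi_{y'}\rangle_f\le4\langle P(\bar\eta)\rangle_f+4k\sum_ia(u_i)^2 .$$

The weights in $\Phi$ sum to at most $CR$. By convexity, $R\langle(\sqrt{\bar\eta}-\sqrt\rho)^2\rangle_f\le CW(\{y\}^{R})$, and also $0.995^rR\rho\le D$. With (23), this bounds the contribution of the first term.

For the second term, conjugation of exchanges gives $|a(u)-a(u')|\le2\|f-T_{uu'}f\|$. On the cube $X=\{y\}^{8R}$, Eq. (8) gives $\sum_Xa^2\le CR^2K_X(f)$. The three-dimensional lattice Hardy inequality, applied after a cutoff, yields
$$\sum_{|u-y|\le5R}\frac{a(u)^2}{(1+|u-y|)^2}\le C\sum_{e\subset X}(\nabla_ea)^2+CR^{-2}\sum_Xa^2\le CK_X(f).$$
This proves (24).

### 5.2 Bad blocks

For $b\in{\mathbb Z}^3$ with $|b|\le m=\lfloor L/(100R)\rfloor$, the *block* $b$ consists of the points of ${\mathbb L}$ in $x+Rb+[-R/2,R/2)^3$. Let $Y_b$ be the average of $\Phi$ over it.

Fix a small constant $\delta$. A point $y$ is *clear* if $\Phi(y)<2\delta$. A block is *good* if $Y_b<\delta$, and *bad* otherwise. At least half of the points of a good block are clear. By (16) and (24), for $f\ge0$ and any set $\Gamma$ of blocks,
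$$\langle\Phi(y)\rangle_f\le r^C[Q(f)+\varepsilon\|f\|^2],\qquad \sum_{b\in\Gamma}\langle Y_b\rangle_f\le r^C[Q(f)+\varepsilon|\Gamma|\,\|f\|^2]. \tag{25}$$

Call two blocks $*$-adjacent if their indices are at distance one. Let $\nu_b$ be the size of the $*$-connected bad cluster containing $b$, with $\nu_b=0$ for good $b$. Put
$$\Xi=\sum_b\vartheta_b\,\nu_b^8,\qquad \vartheta_b=(1+|b|)^{-4}+m^{-3}.$$
We show that
$$\langle1_{\{\Xi>\delta\}}\rangle_f\le r^C[Q(f)+\varepsilon\|f\|^2]. \tag{26}$$

For nonempty $*$-connected $\Gamma$, define
$$\pi_\Gamma=|\Gamma|^8\Big(\sum_{b\in\Gamma}\vartheta_b\Big)\exp\Big[\sigma\sum_{b\in\Gamma}\big(Y_b-\tfrac34\delta\big)\Big].$$
Set $\pi_\emptyset=1$ and $c_\Gamma^2=\pi_\Gamma/\sum_{\Gamma'}\pi_{\Gamma'}$. Call a nonempty $\Gamma$ *active* if $\sum_{b\in\Gamma}Y_b\ge\delta|\Gamma|/2$.

At most $C^k$ connected sets of size $k$ contain a given block, and $\sum_b\vartheta_b\le C$. For a large constant $\sigma$, the inactive sets therefore satisfy $\sum|\Gamma|\pi_\Gamma\le1$. If $\Xi>\delta$, the bad clusters alone give $\sum_{\rm active}\pi_\Gamma\ge\delta$, and so $\sum_{\rm active}c_\Gamma^2\ge\delta/(2+\delta)$.

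We apply (7) to the $c_\Gamma$. Let $\xi_\Gamma=\frac12\log(\pi^e_\Gamma/\pi_\Gamma)$. The arithmetic-geometric mean inequality for the two normalizing sums gives $\sum_\Gamma c_\Gamma c_\Gamma^e\cosh\xi_\Gamma\ge1$, that is,
$$1-\sum_\Gamma c_\Gamma c^e_\Gamma\le\sum_\Gamma c_\Gamma c_\Gamma^e(\cosh\xi_\Gamma-1).$$
One exchange alters a bounded number of the $\Pi_y$. Hence $|\xi_\Gamma|\le C(r/R)^2$, and $\xi_\Gamma$ vanishes outside a fixed set of $C|\Gamma|R^3$ edges. The last term of (7) is thus at most $Cr^4R^{-1}\sum_\Gamma|\Gamma|\,\|c_\Gamma f\|^2$. Since $r^4/R\le\varepsilon$, applying (25) to each $c_\Gamma f$ gives
$$Q(f)\ge\sum_\Gamma\Big\langle c_\Gamma^2\Big(r^{-C}\sum_{b\in\Gamma}Y_b-C\varepsilon|\Gamma|\Big)\Big\rangle_f\ge\frac{\delta}{4r^{C}}\Big\langle\sum_{\rm active}c_\Gamma^2\Big\rangle_f-C\varepsilon\|f\|^2 .$$
This proves (26).

Let $R_1=n^4$ and $R_2=n^{11}$, where $n$ is a fixed power of $r$ chosen at the end. Until then, constants do not depend on this choice. Call a configuration *regular at $x$* if $\Xi\le\delta$ and every site within $R_2$ of $x$ has a clear point within distance $R_1$.

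If the second condition fails, then $\sum_{|y-x|\le2R_2}\Phi(y)\ge\delta(R_1/r)^3$. Equations (25) and (26) therefore give
$$\langle1_{\{\text{not regular at }x\}}\rangle_f\le r^Cn^{21}[Q(f)+\varepsilon\|f\|^2]. \tag{27}$$

### 5.3 A frozen regular configuration

Let $G$ be a function on the holes of a regular configuration. Let ${\cal E}(G)$ be the sum of $(\nabla_eG)^2$ over the empty edges.

If $y$ is not a defect, each plaquette at $y$ has open crossings in both directions. These intersect, and the domino crossings join the crossings of all plaquettes at $y$. Choose a hole $o(y)$ on one of them and write $G(y)=G(o(y))$. Nearest neighbors $y,y'\in{\mathbb L}$ share a plaquette. If neither is a defect, then $|G(y)-G(y')|^2$ is at most $Cr^2$ times the part of ${\cal E}(G)$ within distance $Cr$.

We claim that every clear point $y_0$ of block $0$ satisfies
$$G(y_0)^2\le r^C\big[{\cal E}(G)+L^{-3}\|G\|^2\big]. \tag{28}$$

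In each good block $b\ne0$, let $y_b$ be the clear point with the smallest $|G|$. Then
$$G(y_b)^2\le2(r/R)^3\sum_{y\in b,\ y\ {\rm clear}}G(y)^2 . \tag{29}$$
For nearest-neighbor good blocks $b,b'$, join $y_b$ and $y_{b'}$ by rays in ${\mathbb L}$ to a common random point of $b$. By (9), the rays meet a defect with probability at most $C\delta\le\frac12$. Average over the pairs of rays that meet none, and use Cauchy-Schwarz. The square of the bound (9) is summable in three dimensions. Hence $|G(y_b)-G(y_{b'})|^2$ is at most $r^C$ times the part of ${\cal E}(G)$ within distance $CR$.

For a good block, let $j_b$ be the sum of $|G(y_b)-G(y_{b'})|$ over its good nearest neighbors. Put $j_b=0$ for bad blocks. We have shown that $\|j\|^2\le r^C{\cal E}(G)$.

Call a block $\beta$ *free* if $|\beta-b|>\nu_b$ for every bad $b$. For small $\delta$, the condition $\Xi\le\delta$ implies $\nu_b\le|b|/4$ for every $b$, so block $0$ is free. At most $27\sum_b\nu_b^3\le27\delta m^3$ blocks are not free. Thus at least half of the blocks with $|\beta|\le m/2$ are free.

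We use Kesten's boundary lemma [15]. For a finite $*$-connected subset of ${\mathbb Z}^3$, consider the outside points that are $*$-adjacent to it and joined to infinity by a nearest-neighbor path avoiding it. The lemma states that these points form a nearest-neighbor connected set.

As in Ref. [16], a ray from $0$ to a free $\beta$ with $|\beta|\le m/2$ can therefore be diverted through good blocks around every bad cluster it meets. The detour at $b$ stays within distance $\nu_b$ of $b$. Averaging over these $\beta$ with (9), we obtain
$$\begin{aligned}{\rm avg}_\beta|G(y_0)-G(y_\beta)|&\le C\sum_b(1+|b|)^{-2}\sum_{|b'-b|\le\nu_b}j_{b'}\\&\le C\|j\|\sum_{k\ge0}(2k+1)^3\Big[\sum_{b:\,\nu_b=k}(1+|b|)^{-4}\Big]^{1/2}\\&\le C\|j\|(1+\sqrt\Xi).\end{aligned}$$
By (29), ${\rm avg}_\beta\,G(y_\beta)^2\le Cr^3L^{-3}\|G\|^2$. This proves (28).

### 5.4 Proof of Eq. (12)

For fixed $\zeta$ and $w$, put $G(u)=g(\zeta;u,w)$ on the holes $u\ne w$. Set $G(w)=G(w')$ for some hole $w'$ adjacent to $w$, or $G(w)=0$ if there is none. For another adjacent hole $w''$, symmetry in the tags gives
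$$|G(w')-G(w'')|\le|g(\zeta;w',w)-g(\zeta;w',w'')|+|g(\zeta;w',w'')-g(\zeta;w,w'')| .$$
Both differences are exchanges on empty edges. Let ${\cal D}(\zeta,w)={\cal E}(G)+L^{-3}\|G\|^2$. By (6),
$$\sum_{\zeta,w}{\cal D}(\zeta,w)\le C[Q(g)+L^{-3}\|g\|^2]. \tag{30}$$

Choose translates $\chi_x\ge0$ of a tent function of radius $R_2$, normalized so that $\sum_x\chi_x^2=1$. They satisfy $\sum_x(\nabla_e\chi_x)^2\le CR_2^{-2}$. Put
$$\omega=\tfrac12e^{-|u-w|/R_2},\qquad g_x=\chi_x(u)\,\omega\,g,\qquad {\cal N}=\|\omega g\|^2=\sum_x\|g_x\|^2 .$$
Apply (7) to the functions $\chi_x\omega$ and $\sqrt{1-\omega^2}$. Only edges touching a tag contribute. Since $Q\ge0$ and $\varepsilon\le R_2^{-2}$,
$$\sum_x\big[Q(g_x)+\varepsilon\|g_x\|^2\big]\le Q(g)+Cn^{-22}{\cal N}. \tag{31}$$

The part of $\|g_x\|^2$ on configurations not regular at $x$ is bounded by (27), applied to $\bar g_x$, together with $Q(\bar g_x)\le Q(g_x)$.

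Now let $\zeta$ be regular at $x$, and let $\chi_x(u)\ne0$. A clear point lies within $R_1$ of $u$, and it belongs to block $0$ because $R_2\ll R$. By (28), there is a hole $u'\ne w$ with
$$|u'-u|\le2R_1,\qquad g(\zeta;u',w)^2\le r^C{\cal D}(\zeta,w).$$
Therefore
$$g_x(\zeta;u,w)^2\le2\,[(g_x-T_{uu'}g_x)(\zeta;u,w)]^2+r^C\omega(u,w)^2\,{\cal D}(\zeta,w).$$
By (8), the first term sums to at most $CR_1^5K_X(g_x)$ with $X=\{x\}^{2R_2}$. Equations (5) and (16) give $K_X(g_x)\le C[Q(g_x)+\varepsilon\|g_x\|^2]$. In the second term, the sums over $x$ and $u$ give a factor $CR_2^6$.

Collecting these bounds with (30) and (31), we find
$${\cal N}\le r^C(n^{21}+n^{20})\big[Q(g)+n^{-22}{\cal N}\big]+r^Cn^{66}\big[Q(g)+L^{-3}\|g\|^2\big].$$
Choose $n$ to be a large enough power of $r$ that the coefficient of ${\cal N}$ on the right is at most $\frac12$. The requirements $R_2\ll R$ and $\varepsilon\le R_2^{-2}$ hold for small $D$, uniformly in $h$. Since $p(g)\le4{\cal N}$, Eq. (12) follows, and the theorem is proved.

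## 6 Comparisons and Discussions

First, we compare with the CA method [2]. For $S=1$ and small $D/J$, its variational equations give a small mixing angle and a tilt $\cos\theta_r\simeq h/D$. They thus predict $m_z\simeq h/D$ and $m_\perp^2\simeq1-h^2/D^2$. Equation (3) confirms the first prediction with an error bound. Equation (2) confirms the second up to a factor independent of $h$ and $L$. Because $d_0$ does not depend on $h$, the field may approach $h_c$ at fixed anisotropy, after the thermodynamic limit. This is what determines the exponent $1/2$.

Second, the order implies spontaneous symmetry breaking, by the argument of Ref. [17]. The state $\psi'=S^x_{\rm tot}\psi/\|S^x_{\rm tot}\psi\|$ has energy $E+O(L^{-3})$, because the double commutator of $S^x_{\rm tot}$ with $H$ is $O(L^3)$. The state $(\psi+\psi')/\sqrt2$ has magnetization $m_\perp/\sqrt2$ per site along $x$. By the variational principle, an arbitrarily weak in-plane field produces at least this magnetization as $L\to\infty$.

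Third, the closest rigorous result is the condensation theorem of Ref. [9]. There, particle trajectories are replaced along random routes, and the gas must be dilute. Here the density of spin deviations ranges from zero to half filling, so the constraint on the spin length cannot be treated as a rare collision. The constraint is kept exactly in (10), which holds for every $D>0$ and needs no trajectories. Weak anisotropy is used in the local estimates and in combining (11) with (12).

Finally, the result has limits. The threshold $d_0$ is small and has not been computed, so we make no claim for the value $D/4JZ=0.6$ used as an example in Ref. [2], where $Z$ is the coordination number. We expect that the factor $|\log d|^{-C}$ in (2) can be replaced by $1-o(1)$, but have not proved it. Positive temperatures, two dimensions and the easy-axis model are not treated.

## 7 Conclusions

The field-induced transition of the easy-plane ferromagnet has been established without approximation on the cubic lattice, for every spin $S\ge1$ and sufficiently weak single-ion anisotropy. The ground state has in-plane long-range order if and only if $|h|<(2S-1)D$. The magnetization deficit vanishes linearly at the critical field, and the order parameter vanishes as a square root.
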